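\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,times,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ben}{\begin{enumerate}[{\rm (1)}]}
\newcommand{\een}{\end{enumerate}}
\newcommand{\rr}{\mathbb R}\newcommand{\zz}{\mathbb Z}\newcommand{\nn}{\mathbb N}
\newcommand{\e}{\mathrm e}\renewcommand{\i}{\mathrm i}\renewcommand{\d}{\mathrm d}
\newcommand{\cO}{\mathcal O}\newcommand{\cN}{\mathcal N}\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}\newcommand{\cE}{\mathcal E}\newcommand{\cQ}{\mathcal Q}
\newcommand{\eq}{\mathrm{eq}}\newcommand{\tn}{\tilde n}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\begin{document}
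\title{Approach to equilibrium, the $H$-theorem,\\ and counting statistics in a locally interacting Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract.}
We consider an isolated chain of length $L$ carrying fermions which are free, except for a two-body interaction of fixed strength $\lambda$ on a few sites at one end. An example is the XX spin chain with a single Ising bond. Initially the chain consists of macroscopic pieces, each with its own temperature or, more generally, its own distribution of particle energies. We prove that the chain thermalizes for every small $\lambda\neq0$. At times $t=sL$, in the limit $L\to\infty$ followed by $s\to\infty$, its state converges locally, in time mean, to the Gibbs state fixed by the conserved energy and particle number. The Full Counting Statistics of the exchanged heat concentrates on the thermodynamic value. There is no weak coupling limit, no randomness and no ergodic hypothesis. We derive from the Hamiltonian dynamics a nonlinear kinetic equation valid for all $s$, and prove an $H$-theorem for it. The tools are a Wick calculus for oscillating kernels and the dynamical entropy of Connes, Narnhofer and Thirring.}

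\section{Introduction}

An isolated macroscopic body, whatever its preparation, ends up in a state described by its temperature and density. Most rigorous work on this $0^{\rm th}$ law deals with \emph{return to equilibrium}: a small system is attached to an infinite reservoir which is already thermal, and acquires its temperature (see \cite{DJP}). This is the setting in which Jak\v si\'c, Panangaden, Panati and Pillet \cite{JPPP} prove the first law at the level of Full Counting Statistics (FCS). It leaves open how the reservoir became thermal. The free gases that serve as reservoirs never do so by themselves, since they keep their distribution of particle energies forever \cite{LR}. To show that an isolated system, macroscopically far from equilibrium, reaches its Gibbs state is the problem of \emph{approach to equilibrium}; see \cite{JPT,JPS1}.

Planck argued that one speck of carbon turns arbitrary radiation in a reflecting cavity into black body radiation \cite{Pl}. We prove a statement of this kind for a lattice Fermi gas with an interaction localized at one end of its container. After a Jordan--Wigner transformation, the simplest example is the spin chain
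\begin{equation}\label{xx}
H_L=-\frac14\sum_{x=1}^{L-2}\big(\sigma^1_x\sigma^1_{x+1}+\sigma^2_x\sigma^2_{x+1}\big)+\frac\lambda4(1+\sigma^3_1)(1+\sigma^3_2).
\end{equation}
Our main result (Theorem~\ref{main}) says that for $0<|\lambda|<\lambda_0$ this chain thermalizes on the time scale $L$. The threshold $\lambda_0$ depends neither on $L$ nor on the initial temperatures. The result has two components. Theorem~\ref{kinetic} shows that at every time $sL$ the bulk of the chain is described by a distribution function, which obeys free transport with a nonlinear boundary condition. This boundary condition contains the many-body scattering to all orders in $\lambda$. Theorem~\ref{H} shows that the entropy of the distribution function increases and that the function converges to the Fermi--Dirac law.

Let us describe the earlier work. For infinitely extended, locally interacting fermions, scattering theory and steady states were developed in \cite{BM,FMU,JOP}. There the incoming distribution is given once and for all, and the gas does not thermalize. Macroscopic thermalization of isolated systems has been proved for coarse-grained densities of free fermions \cite{ST}, and for randomly perturbed Hamiltonians \cite{RSTTV}. The quantum Boltzmann equation for a bulk interaction is studied in \cite{Hu,ESY,LS}, formally or under unproved hypotheses. Long time derivations of kinetic equations for classical waves and hard spheres \cite{DH,DHM} are carried out in limits where the interaction strength or the diameter vanishes. In the physics literature, thermalization by a single defect has been observed numerically \cite{BLGR}, and transport through an interacting defect is discussed in \cite{Ba}. We know of no earlier proof that all local observables reach their Gibbs values, starting from a non-thermal distribution of energies, under an explicit nearest-neighbor Hamiltonian with fixed parameters.

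The proof borrows several ideas. Gaussian behavior is deduced from the vanishing of partial contractions, as in the fourth moment theorem \cite{NP}. It is propagated by polynomial approximation, as in the analysis of message passing algorithms \cite{BLM}. The $H$-theorem uses the dynamical entropy \cite{CNT,SV} and the quantum version \cite{DMTL} of Marton's transportation argument. The resulting Lemma~\ref{entropy} is a quantitative form of the maximal entropy property of quasi-free states \cite{LR,JPS2}. The large time analysis follows the usual scheme of kinetic theory \cite{De}.

We do not treat translation invariant interactions or large $\lambda$, and we say nothing about the limit $t\to\infty$ at fixed $L$.

Section~\ref{sec-setting} describes the model and Section~\ref{sec-review} recalls its scattering theory. The results are stated in Section~\ref{sec-results}, explained informally in Section~\ref{sec-motivation}, and proved in Section~\ref{sec-proofs}. The standard facts that we use are listed in Appendix~\ref{app}.

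\section{Mathematical setting and assumptions}\label{sec-setting}

For an interval $I\subset\zz$, let $\cO_I$ be the CAR algebra over $\ell^2(I)$, with $a(f)$ antilinear in $f$ and $a_x=a(\delta_x)$. For $0\le C\le1$, $\omega_C$ denotes the gauge invariant quasi-free state with $\omega_C(a^*(g)a(f))=\langle f|Cg\rangle$. Let $h_I$ be the compression to $\ell^2(I)$ of the operator $u(x)\mapsto-\frac12(u(x+1)+u(x-1))$. A particle of momentum $k$ has energy and speed
\[
E=-\cos k,\qquad v=|\sin k|=\sqrt{1-E^2}.
\]
As a function of $E$, the momentum $k$ is taken in $]0,\pi[$. Then $p_x(E)=\sin(kx)/\sin k$ is a polynomial in $E$.

The gas lives on $\Lambda_L=\{1,\dots,L-1\}$, and we write $h_L=h_{\Lambda_L}$. Its dynamics $\tau_L^t(A)=\e^{\i tH_L}A\e^{-\i tH_L}$ is generated by
\[
H_L=\d\Gamma(h_L)+\lambda V,\qquad
V=V^*=\sum_{x_1,\dots,x_4=1}^RV_{x_1x_2x_3x_4}\,a^*_{x_1}a^*_{x_2}a_{x_3}a_{x_4}.
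\]
The integer $R$ and the coefficients do not depend on $L$, and the coefficients are antisymmetric in $(x_1,x_2)$ and in $(x_3,x_4)$. Our first assumption is a Fermi golden rule condition.

\begin{quote}{\bf Assumption (G)} The polynomial $P_V=\sum V_{x_1x_2x_3x_4}\,p_{x_1}(E_1)\cdots p_{x_4}(E_4)$ does not vanish identically on the hyperplane $E_1+E_2=E_3+E_4$.
\end{quote}
For the chain \eqref{xx} one has $V=a_1^*a_1a_2^*a_2$. In this case $P_V$ is a nonzero multiple of $(E_1-E_2)(E_3-E_4)$, so {\bf (G)} holds.

The second assumption describes the initial state $\omega_L$.

\begin{quote}{\bf Assumption (I)} There are $0=\xi_0<\dots<\xi_q=1$ and continuous functions $\varrho_i:[-1,1]\to\,]0,1[$ such that $\omega_L=\omega_{C_L}$, where
\[
C_L=\bigoplus_{i=1}^q\varrho_i(h_{I_i}),\qquad I_i=\Lambda_L\,\cap\,]\xi_{i-1}L,\xi_iL].
\]
\end{quote}
If $\varrho_i(E)=(1+\e^{\beta_i(E-\mu_i)})^{-1}$, then $\omega_L$ describes $q$ bodies in thermal equilibrium at different temperatures, brought into contact at time $0$. We set $\varrho(\xi,E)=\varrho_i(E)$ for $\xi\in\,]\xi_{i-1},\xi_i]$.

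Thermodynamics predicts that the final distribution is
\[
n_\eq(E)=(1+\e^{\beta E-\nu})^{-1},
\]
where the real parameters $\beta,\nu$ are fixed by the conservation laws
\begin{equation}\label{laws}
\int_{-\pi}^\pi E^j\,n_\eq(E)\,\d k=\int_0^1\!\int_{-\pi}^\pi E^j\varrho(\xi,E)\,\d k\,\d\xi,\qquad j=0,1.
\end{equation}
There is at most one solution. Indeed, two solutions $n,n'$ satisfy $\int(n-n')\big(\log\frac n{1-n}-\log\frac{n'}{1-n'}\big)\d k=0$. Existence is standard and also follows from our proof. The corresponding Gibbs state on $\cO_\zz$ is $\omega_\eq=\omega_{n_\eq(h_\zz)}$.

\section{Review of scattering theory}\label{sec-review}

Consider the half-line $\nn=\{1,2,\dots\}$. We identify $\ell^2(\nn)$ with $L^2(]-1,1[,\d E)$ through
\[
\delta_x\mapsto\phi_x(E)=\sqrt{2v/\pi}\;p_x(E),
\]
so that $h_\nn$ becomes multiplication by $E$. Let $\tau_0$ and $\tau$ be the dynamics on $\cO_\nn$ generated by $\d\Gamma(h_\nn)$ and by $\d\Gamma(h_\nn)+\lambda V$. The next result is known \cite{BM,FMU,JOP}. We prove it in Section~\ref{sec-prelim} because we need the formulas.

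\begin{proposition}\label{moller}
For small $|\lambda|$, the strong limits $\gamma_\pm=\lim_{t\to\pm\infty}\tau^t\circ\tau_0^{-t}$ exist and are $*$-automorphisms of $\cO_\nn$. They commute with the gauge group, and $\tau^t\circ\gamma_\pm=\gamma_\pm\circ\tau_0^t$.
\end{proposition}

Let $\cN$ be the set of measurable functions $n:\,]-1,1[\,\to[0,1]$. It is weakly compact in $L^2$. If $n\in\cN$, then $\omega_n\circ\tau^t\to\omega_n\circ\gamma_-^{-1}$ as $t\to\infty$. Thus in infinite volume every distribution $n$ leads to its own steady state. For $n=n_\eq$ the limit
\[
\omega_{\eq,\lambda}=\omega_{n_\eq}\circ\gamma_-^{-1}
\]
is the unique KMS state of the interacting half-line with parameters $\beta,\nu$.

The scattering automorphism $\gamma=\gamma_-^{-1}\circ\gamma_+$ commutes with $\tau_0$. The outgoing state $\omega_n\circ\gamma$ is in general not quasi-free. It is gauge invariant and $\tau_0$-invariant, so its two-point function is given by an element of $\cN$. Set $\eta(p)=-p\log p-(1-p)\log(1-p)$.

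\begin{definition}
The \emph{collision map} $\cC:\cN\to\cN$ and the \emph{entropy production} $\sigma$ are defined by
\[
\omega_n\big(\gamma(a^*(g)a(f))\big)=\langle f|(\cC n)g\rangle,\qquad
\sigma[n]=\int_{-1}^1\big(\eta(\cC n)-\eta(n)\big)\,\d E .
\]
\end{definition}

\section{The zeroth law and full counting statistics}\label{sec-results}

We write $\omega_{L,s}=\omega_L\circ\tau_L^{sL}$. For a local $A\in\cO_\zz$ and $\xi\in\,]0,1[$, let $A_\xi$ be the translate of $A$ by $\lfloor\xi L\rfloor$.

For a real continuous function $g$, let $K=L^{-1}\d\Gamma(g(h_{I_i}))=\sum_eeP_e$. If $g(E)=E$, this is the energy of the $i$-th body divided by $L$. Suppose that $K$ is measured at time $0$ and again at time $sL$. As in \cite{JPPP}, the FCS of its increase is the probability measure
\[
\mathbb P_{K,L,s}(S)=\sum_{e'-e\in S}\omega_L\big(P_e\,\tau_L^{sL}(P_{e'})P_e\big).
\]
Our main result is:

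\begin{theorem}\label{main}
Suppose that {\bf (G)} holds. There is $\lambda_0>0$, depending only on $V$, such that the following holds for $0<|\lambda|<\lambda_0$ and every initial state satisfying {\bf (I)}.
\ben
\item For every $\xi\in\,]0,1[$ and every local $A\in\cO_\zz$,
\[
\lim_{T\to\infty}\lim_{L\to\infty}\int_T^{T+1}\big|\omega_{L,s}(A_\xi)-\omega_\eq(A)\big|\,\d s=0.
\]
\item For every local $A\in\cO_\nn$,
\[
\lim_{T\to\infty}\lim_{L\to\infty}\int_T^{T+1}\big|\omega_{L,s}(A)-\omega_{\eq,\lambda}(A)\big|\,\d s=0.
\]
\item The weak limit $\lim_{s\to\infty}\lim_{L\to\infty}\mathbb P_{K,L,s}$ exists and is the Dirac measure at
\[
(\xi_i-\xi_{i-1})\int_{-\pi}^\pi g(E)\big(n_\eq(E)-\varrho_i(E)\big)\frac{\d k}{2\pi}.
\]
\een
\end{theorem}

\begin{remark}
\ben
\item The theorem is false for $\lambda=0$. The distribution $\sum_i(\xi_i-\xi_{i-1})\varrho_i$ is then conserved, and in general it is not of Fermi--Dirac form.
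\item The time scale $L$ cannot be shortened, since the interaction is not felt at $\xi L$ before a time of order $L$.
\item For $g(E)=E$, the limiting heats in Part (3) add up to zero by \eqref{laws}. This is the first law.
\een
\end{remark}

Theorem~\ref{main} follows from a description of the gas at all macroscopic times.

\begin{definition}\label{defkin}
The \emph{kinetic equation} for $n(s,E)=n_s(E)$, $s>0$, is
\begin{equation}\label{kin}
n(s,E)=\varrho\big(1-|1-sv|,E\big)\quad\text{for }0<s<2/v,\qquad
n(s+2/v,E)=(\cC n_s)(E).
\end{equation}
The associated \emph{phase space distribution} is given, for $0<k<\pi$, by
\[
w_{s,\xi}(k)=n\big(s+(2-\xi)/v,E\big),\qquad w_{s,\xi}(-k)=n\big(s+\xi/v,E\big).
\]
\end{definition}

Since $2/v\ge2$, Eq.~\eqref{kin} has a unique solution up to null sets, constructed step by step in $s$. We denote by $\omega_w$ the gauge invariant quasi-free state on $\cO_\zz$ with $\omega_w(a_x^*a_y)=\int_{-\pi}^\pi w(k)\e^{\i k(y-x)}\frac{\d k}{2\pi}$.

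\begin{theorem}\label{kinetic}
Suppose that {\bf (I)} holds and that $|\lambda|<\lambda_0$. Let $\xi\ne\xi'$ be points of $]0,1[$, let $A,A'\in\cO_\zz$ and $B\in\cO_\nn$ be local, and let $T<\infty$. As $L\to\infty$,
\[
\omega_{L,s}(A_\xi A'_{\xi'})\to\omega_{w_{s,\xi}}(A)\,\omega_{w_{s,\xi'}}(A'),\qquad
\omega_{L,s}(B)\to\omega_{n_s}(\gamma_-^{-1}(B))
\]
in $L^1([0,T],\d s)$.
\end{theorem}

\begin{theorem}\label{H}
Under the assumptions of Theorem~\ref{main}, $\sigma[n]\ge0$ for all $n\in\cN$. The entropy $\mathsf S(s)=\int_0^1\int_{-\pi}^\pi\eta(w_{s,\xi}(k))\frac{\d k}{2\pi}\d\xi$ satisfies
\begin{equation}\label{balance}
\mathsf S(s)=\mathsf S(0)+\frac1{2\pi}\int_0^s\sigma[n_u]\,\d u,
\end{equation}
and
\[
\lim_{s\to\infty}\int_0^1\!\int_{-\pi}^\pi|w_{s,\xi}(k)-n_\eq(E)|\,\d k\,\d\xi=0 .
\]
\end{theorem}

\section{Motivation of Definition~\ref{defkin}}\label{sec-motivation}

This section is informal and is not used in the proofs. The number $n(s,E)$ is the occupation of the particles of energy $E$ that reach the interaction region at time $sL$. They scatter, cross the chain, and come back after a time $2L/v$. Equivalently, $w$ solves
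\[
\partial_sw+\sin k\,\partial_\xi w=0,
\]
with specular reflection at $\xi=1$ and the boundary condition $w_{\rm out}=\cC w_{\rm in}$ at $\xi=0$. To second order in $\lambda$, $\cC n-n$ is a Boltzmann collision integral with kernel proportional to $v_1v_2v_3v_4|P_V|^2$.

The equation assumes molecular chaos: the incoming state must be quasi-free, although the outgoing state is not. The reason is that correlated particles leave with different speeds and do not return together. In the proof each round trip appears as a phase $\e^{2\i Lk(E)}$, where $E$ is the total energy of a group of particles. For positive times all these phases have the same sign. They cannot cancel, and this is the source of irreversibility.

\section{Proofs}\label{sec-proofs}

\subsection{Notation and preliminaries}\label{sec-prelim}

A repeated index $y$ is summed from $1$ to $R$. We write $\tn=1-n$, and $f_j=f(E_j)$ for functions of one energy. The kernel
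\[
U_{xy}(t)=\langle\delta_x|\e^{-\i th_\nn}\delta_y\rangle=\frac2\pi\int_{-1}^1v\,p_xp_y\,\e^{-\i tE}\d E
\]
is $O(|t|^{-3/2})$, hence integrable. The commutator $F_y=[a_y,V]$ is a cubic polynomial in $a_1^\#,\dots,a_R^\#$. We write $F_y(\psi)$ for the same polynomial in operators $\psi_1^\#,\dots,\psi_R^\#$. Consider the equation
\begin{equation}\label{YF}
\psi_x(t)=\chi_x(t)-\i\lambda\int_0^\infty U_{xy}(u)F_y(\psi(t-u))\,\d u .
\end{equation}

Let $\mathfrak W$ be the Banach $*$-algebra of formal series
\[
\sum\int z_1(-u_1)\cdots z_d(-u_d)\,\d\mu(u).
\]
The sum runs over words $z_1\cdots z_d$ in the letters $\chi_x,\chi_x^*$, $x\le R$, each word carries a complex measure $\mu$ on $[0,\infty[^d$, and the norm is $\sum2^d\|\mu\|$. For small $|\lambda|$, the right-hand side of \eqref{YF} is a strict contraction of the ball of radius $3$ in $\mathfrak W^R$. Let $\Psi$ be its fixed point and $J_y=F_y(\Psi)$. Only words of odd length occur in $J_y$, and $J_y=F_y(\chi(0))+O(\lambda)$ in $\mathfrak W$.

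The same contraction works for operator valued functions with the supremum norm. Hence, if $\psi_x$ and $\chi_x$, $x\le R$, are bounded by $2$ and satisfy \eqref{YF}, then
\begin{equation}\label{J}
F_y(\psi(t))=J_y[\chi](t).
\end{equation}
The right-hand side is the norm convergent series obtained by substituting $\chi_x^\#(t-u_i)$ for the letters.

\begin{proof}[Proof of Proposition~\ref{moller}]
Differentiating $\tau^t(\tau_0^{-t}(a_x))$ shows that the limits exist, with
\begin{equation}\label{cook}
\gamma_\pm(a_x)=a_x-\i\lambda\int_0^{\pm\infty}U_{xy}(-u)\tau^u(F_y)\,\d u .
\end{equation}
They are isometric $*$-morphisms with the stated covariance properties. The functions $\psi_x(t)=\tau^t(a_x)$ and $\chi_x(t)=\gamma_-(\tau_0^t(a_x))$ satisfy \eqref{YF}. By \eqref{J}, the range of $\gamma_-$ contains $\tau^t(F_y)$, and by \eqref{cook} it then contains every $a_x$. The proof for $\gamma_+$ is the same with time reversed.
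\end{proof}

Let $J^0_y(t)$ be the series $J_y$ evaluated on the free fields $\tau_0^t(a_x)$. The proof gives
\begin{equation}\label{series}
\gamma_-^{-1}(a_x)=a_x-\i\lambda\int_{-\infty}^0U_{xy}(-u)J^0_y(u)\,\d u,\qquad
\gamma(a_x)=a_x-\i\lambda\int_\rr U_{xy}(-u)J^0_y(u)\,\d u .
\end{equation}

Let $\Delta=\{E\in\,]-1,1[^4\;:E_1+E_2=E_3+E_4\}$. It carries the Lebesgue measure of any three of the coordinates.

\begin{lemma}\label{vertex}
Suppose that {\bf (G)} holds. There is $\lambda_0>0$ such that for $|\lambda|<\lambda_0$ and $n\in\cN$ there are bounded functions $t_n$ on $]-1,1[$ and $\Gamma_n$ on $\Delta$ with the following properties.
\ben
\item Let $f,g,g',g''$ be bounded, $X=\gamma(a(f))$, and $B=\wick{a^*(g')a^*(g'')a(g)}$, Wick ordered with respect to $\omega_n$. Then
\begin{align*}
\omega_n(Xa^*(g))&=\int\bar fg\,t_n\tn\,\d E,&
\omega_n(XB)&=\lambda\int_\Delta\bar f_1\bar g_2g'_3g''_4\,\Gamma_n\,n_2\tn_3\tn_4,\\
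\omega_n(a^*(g)X)&=\int\bar fg\,t_nn\,\d E,&
\omega_n(BX)&=\lambda\int_\Delta\bar f_1\bar g_2g'_3g''_4\,\Gamma_n\,\tn_2n_3n_4 .
\end{align*}
\item $|t_n|\ge1/2$, and $\Gamma_n\ne0$ almost everywhere.
\item If $n^{(j)}\to n$ weakly, then $\Gamma_{n^{(j)}}\to\Gamma_n$ pointwise and boundedly.
\een
\end{lemma}

\begin{proof}
By continuity in $f\in L^2$, it suffices to prove (1) for $f=\e^{\i tE}\phi_x$. Insert \eqref{series} and apply Wick's rule to each word of $J^0_y$. One letter of the word is paired with $a^*(g)$, or three letters are paired with the factors of $B$. The remaining letters contribute an expectation of modulus at most $1$. Since the word has odd length, reversing the order of $X$ and $a^*(g)$, or of $X$ and $B$, only exchanges $n$ and $\tn$ in these pairings. The integral over $u$ in \eqref{series} imposes energy conservation. The resulting series converge uniformly in $n$, since $\sum d^3\|\mu\|<\infty$.

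This gives (1), with $t_n=1+O(\lambda)$ and $\Gamma_n=\sqrt{v_1v_2v_3v_4}\,\mathcal G_n$, where
\[
\mathcal G_n=\sum_{x_1,\dots,x_4\le R}p_{x_1}(E_1)\cdots p_{x_4}(E_4)\int_{[0,\infty[^3}\e^{\i(u_3E_3+u_4E_4-u_2E_2)}\,\d\mu_{n,x}(u),
\]
$E_1=E_3+E_4-E_2$, and the $\mu_{n,x}$ are finite measures. Part (3) follows by dominated convergence.

Since $J_y=F_y+O(\lambda)$, we have $\mathcal G_n=cP_V+O(\lambda)$ with a constant $c\ne0$, uniformly in $n$ and locally uniformly in $(E_2,E_3,E_4)\in\rr^3$. By {\bf (G)}, $\mathcal G_n\not\equiv0$ for small $\lambda$. In each of its three variables, $\mathcal G_n$ extends holomorphically to a half-plane, continuously up to the boundary and with polynomial growth. By the theorem of F.~and M.~Riesz, applied to one variable after another, its zero set is a null set.
\end{proof}

From now on $\lambda_0$ is fixed, and so small that also $|\lambda_0|\int_0^\infty\sum_y|U_{xy}(u)|\,\|F_y\|\,\d u\le1$ for $x\le R$.

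\subsection{Proof of Theorem~\ref{kinetic}}

We may take $T$ to be an integer. It suffices to show that every sequence of values of $L$ has a subsequence along which the theorem holds. We therefore assume that $L$ has constant parity, that $\lfloor\xi L\rfloor$ is constant modulo $4$, and that $\lfloor\xi L\rfloor-\xi L$ converges, and likewise for $\xi'$. Throughout, $s=t/L$.

We first represent all the states $\omega_L$ on one Fock space. Choose $0<\epsilon<1/2$ with $\epsilon\le\varrho_i\le1-\epsilon$. Let $a^{(1)},a^{(2)}$ be the annihilation operators of the CAR algebra over $\ell^2(\nn)\oplus\ell^2(\nn)$. Let $\omega$ be the quasi-free state with density $\epsilon\oplus(1-\epsilon)$, and $\Omega$ its GNS vector. Put
\[
r_1(p)=\sqrt{\frac{1-\epsilon-p}{1-2\epsilon}},\qquad r_2(p)=\sqrt{\frac{p-\epsilon}{1-2\epsilon}} .
\]
The map $a(f)\mapsto\sum_ja^{(j)}(r_j(C_L)f)$ embeds $\cO_{\Lambda_L}$ in this algebra, and $\omega$ restricts to $\omega_L$.

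Write $a^{(j)}(f)=\int\bar f(E)a^{(j)}(E)\,\d E$. The symbol $b(E)$ will denote any of the four distributions $a^{(j)}(E)$, $a^{(j)*}(-E)$. Then $\omega(b(E)b'(E'))$ is a constant multiple of $\delta(E+E')$. Let
\[
\kappa(E)=\arcsin E=k(E)-\pi/2\quad\text{for }|E|<1,\qquad \kappa(E)=1/E\quad\text{for }|E|>1.
\]
This function is odd and piecewise analytic, and each of its derivatives is nonzero almost everywhere. For a set $I$ of indices put $E_I=\sum_{i\in I}E_i$, and let $[d]=\{1,\dots,d\}$.

\begin{definition}
A \emph{field} $X$ is an operator valued function of $t\in\rr$ which also depends on $L$. Limits of fields refer to the seminorm
\[
\|X\|_*^2=\limsup_{L\to\infty}\int_\rr\|X(sL)\Omega\|^2\,\d s .
\]
A field is \emph{bounded} if it takes values in the CAR algebra, is uniformly bounded in norm, and vanishes outside a fixed bounded set of values of $s$. A \emph{monomial} of degree $d$ is a field
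\begin{equation}\label{mono}
X(t)=\int_{]-1,1[^d}\mathfrak a(s,E)\,\exp\Big(\i L\sum_{\emptyset\ne I\subset[d]}c_I\kappa(E_I)-\i tE_{[d]}\Big)\wick{b_1(E_1)\cdots b_d(E_d)}\,\d E,
\end{equation}
where the amplitude $\mathfrak a\in L^2\cap L^\infty$ and the real coefficients $c_I$ do not depend on $L$. It is \emph{retarded} if all $c_I\in\{0,2,4,\dots\}$. It is \emph{connected} if $d$ is odd and either $d=1$ or $c_{[d]}\ne0$. A (retarded, connected) \emph{polynomial} is a finite sum of (retarded, connected) monomials.
\end{definition}

The adjoint of a monomial is a monomial with the same coefficients, because $\kappa$ is odd. We call \emph{negligible} a Wick polynomial of bounded degree whose kernels are bounded in $L^2(\d E)$ uniformly in $L,s$, and tend to zero in $L^2(\d s\,\d E)$. Multiplication by a polynomial preserves this property, by \ref{A-wick}.

\begin{lemma}\label{contraction}
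\ben
\item Up to a negligible field, the product of two polynomials is a polynomial, which is retarded if both factors are.
\item If $X,Y$ are connected, then $XY-\wick{XY}-\omega(XY)$ is negligible.
\item If $Q_1,\dots,Q_r$ are connected, then $\omega(Q_1\cdots Q_r)$ is given by Wick's rule in terms of the $\omega(Q_iQ_j)$, up to an error which tends to zero for a.e.\ $s$.
\een
\end{lemma}

\begin{proof}
Let $X,Y$ be monomials. Consider the term of the Wick expansion of $XY$ in which a nonempty set $M$ of variables of $X$ is contracted with variables of $Y$. Contracted energies are opposite, so they disappear from the factors $\e^{-\i tE_{[d]}}$. Change the sign of the free variables of $Y$. Since $\kappa$ is odd, the total phase becomes $L\Phi$, with
\[
\Phi=\sum_Ic'_I\kappa(E_I),
\]
where $I$ runs over subsets of all variables, free or contracted. A term coming from $X$ can combine with a term coming from $Y$ only if $I\subset M$.

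If $c'_I=0$ whenever $I$ meets $M$, the contraction is a monomial whose coefficients are among those of $X$ and $Y$. Otherwise, choose a maximal set $I$ which meets $M$ and has $c_I'\ne0$, and pick $m\in I\cap M$. By maximality,
\[
\Big(\prod_{i\in I}\partial_i\Big)\Phi=c'_I\,\kappa^{(|I|)}(E_I)\ne0\quad\text{a.e.}
\]
As $\Phi$ is analytic off finitely many hyperplanes, it follows that $\partial_m\Phi\ne0$ a.e. By the Riemann--Lebesgue lemma, the integral over $E_m$ tends to zero for a.e.\ value of the other variables. By dominated convergence the contraction is negligible. This proves (1).

If $X$ is connected and $M$ does not contain all its variables, then the term $c_{[d]}\kappa(E_{[d]})$ of $X$ is not cancelled, and we are in the second case. The same holds for $Y$. This proves (2).

For (3), expand in pairings of the variables. Suppose that two factors share some variables, but not all variables of both. By the Cauchy--Schwarz inequality, the term is bounded by a constant times the norm of this partial contraction, which tends to zero. The remaining terms match the factors in pairs. They carry the sign of the matching, since all degrees are odd.
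\end{proof}

The next lemma passes from polynomials to bounded fields. It is the only place where we use that $\omega_L$ is faithful uniformly in $L$.

\begin{lemma}\label{bounded}
Let $Y_1,\dots,Y_r$ be bounded fields which are limits of connected polynomials.
\ben
\item $\omega(Y_1\cdots Y_r)$ is given by Wick's rule in terms of the $\omega(Y_iY_j)$, up to an error which tends to zero in $L^1(\d s)$.
\item If the approximating polynomials are also retarded and $r$ is odd, then $Y_1\cdots Y_r$ is a limit of retarded polynomials of odd degrees.
\een
\end{lemma}

\begin{proof}
Let $Y$ be a bounded field, $Q$ a connected polynomial and $P$ a monomial. Put $Z=PP^*$. The KMS relation \eqref{kms} gives
\[
\|(Y-Q)P\Omega\|^2=c_P\langle(Y-Q)Z\Omega|(Y-Q)\Omega\rangle,
\]
and therefore
\begin{equation}\label{stab}
\|(Y-Q)P\|_*^2\le c_P\big(\|YZ\|_*+\|QZ\|_*\big)\|Y-Q\|_* .
\end{equation}
By Lemma~\ref{contraction}(2),
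\[
\|QZ\Omega\|^2=\|Q\Omega\|^2\|Z\Omega\|^2+\langle Z\Omega|\wick{Q^*Q}Z\Omega\rangle+o(1).
\]
Only components of $Q$ of degree at most $4\deg P$ contribute to the second term. Their antisymmetrized kernels have norm at most $C_P\|Q\Omega\|$. Hence $\|QZ\|_*\le C_P'\|Q\|_*$, with a constant which does not depend on $Q$, not even through its degree. So \eqref{stab} shows that $QP\to YP$ when $Q\to Y$.

Given $\delta>0$, we can now choose approximations $Q_r,Q_{r-1},\dots,Q_1$ of $Y_r,\dots,Y_1$, in this order, so that
\[
\|Y_{i_1}\cdots Y_{i_p}-Q_{i_1}\cdots Q_{i_p}\|_*<\delta\qquad\text{for all }i_1<\dots<i_p .
\]
At each step we use the boundedness of the $Y_i$, and the fact that a product of the $Q_i$ already chosen is a polynomial up to a negligible field. Part (2) follows from Lemma~\ref{contraction}(1). Lemma~\ref{contraction}(3) gives Part (1) with convergence in measure, which suffices because the fields are bounded.
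\end{proof}

Let $\cK$ be the Hausdorff completion, for $\|\cdot\|_*$, of the polynomials of odd degrees. A limit of such polynomials defines an element of $\cK$. A bounded function $f(s,E)$ acts on \eqref{mono} by multiplying the amplitude by $f(s,E_{[d]})$. The time shift $X\mapsto X(\cdot+u)$ acts as $\e^{-\i uE}$.

By the proof of Lemma~\ref{contraction}, only pairings of variables with identical phases contribute to the limit of an inner product. Integrating these over the hyperplanes $E_{[d]}=E$, we obtain a function $W_{X,Y}\in L^1(\rr^2)$ such that
\begin{equation}\label{W}
\langle X(sL)\Omega|Y(sL+u)\Omega\rangle\to\int W_{X,Y}(s,E)\,\e^{-\i uE}\,\d E\qquad\text{in }L^1(\d s).
\end{equation}
The form $W$ is sesquilinear, $W_{X,fY}=fW_{X,Y}$, and $\int|f|^2W_{X,X}=\|fX\|_*^2$. Hence $W$ is positive, and both $W$ and \eqref{W} extend to $\cK$. We note that
\begin{equation}\label{orth}
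W_{X,Y}=0\quad\text{if $X,Y$ are monomials with different top coefficients $c_{[d]}$.}
\end{equation}

Let $\ell=\ell_L$ be integers such that $\i^\ell$ is constant and $\ell-cL$ converges for some $c\in\rr$. Denote by $D_\ell$ the Fourier multiplier in $t$ which multiplies $\e^{-\i tE}$ by $1_{|E|<1}\e^{\i\ell k(E)}$. It is a contraction for $\|\cdot\|_*$, by Plancherel's theorem for the vector valued function $X(t)\Omega$.

\begin{lemma}\label{delay}
Up to a field of seminorm zero, $D_\ell$ maps \eqref{mono} to the monomial with top coefficient $c_{[d]}+c$, the same other coefficients, and amplitude
\[
\zeta(E_{[d]})\;\mathfrak a\big(s-c/v(E_{[d]}),E\big).
\]
Here $\zeta$ depends only on the sequence $\ell$, and $|\zeta(E)|=1_{|E|<1}$. In particular,
\[
W_{D_\ell X,D_\ell Y}(s,E)=1_{|E|<1}W_{X,Y}(s-c/v,E).
\]
If $c>0$, then $D_\ell$ maps retarded polynomials of odd degrees to connected polynomials.
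\end{lemma}

\begin{proof}
Write $\mathfrak a=\int\hat{\mathfrak a}(\theta,E)\e^{-\i\theta s}\d\theta$. The multiplier is evaluated at $E_{[d]}+\theta/L$. For $|E|<1$ we have $\ell\,[k(E+\theta/L)-k(E)]\to c\theta/v$ and
\[
\e^{\i\ell k(E)}=\i^\ell\,\e^{\i(\ell-cL)\kappa(E)}\,\e^{\i cL\kappa(E)}.
\]
The claim follows by dominated convergence in $L^2(\d\theta\,\d E)$. For a retarded monomial the new top coefficient is at least $c$.
\end{proof}

The same argument shows that a Fourier multiplier which is independent of $L$ and continuous on $[-1,1]$ acts on $\cK$ as multiplication by the same function of $E$. We will also use objects which belong to $\cK$ only after multiplication by the indicator function of an arbitrary compact subset of $\rr\times\,]-1,1[$. The operators $D_\ell$ and the form $W$ extend to them.

We now turn to the dynamics. Poisson summation gives, for a polynomial $g$,
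\begin{equation}\label{poisson}
\langle\delta_z|g(h_L)\e^{-\i th_L}\delta_x\rangle=\sum_{m\in\zz}\int_{-1}^1\phi_z\phi_x\,g\,\e^{2\i mLk-\i tE}\,\d E .
\end{equation}
In what follows $x$ is either fixed, or equal to $\lfloor\xi L\rfloor$ or $\lfloor\xi'L\rfloor$ plus a fixed integer. Let $\psi_x^0(t)=a(\e^{\i th_L}\delta_x)$, and define the source
\[
G^0(t)=\sum_{j=1,2}\int_{|s|v<1}\frac{r_j(\varrho(|s|v,E))}{\i\sqrt{2\pi v}}\,\e^{-\i tE}a^{(j)}(E)\,\d E .
\]

\begin{lemma}\label{free}
On $0<s<T$ we have $\psi_x^0=\sum_{m\in\zz}(D_{2mL+x}-D_{2mL-x})G^0$ in $\cK$. Only finitely many terms contribute, and for fixed $x$ only terms with $m\ge0$.
\end{lemma}

\begin{proof}
The kernel of $\psi^0_x(t)$ with respect to $a^{(j)}$ is $r_j(C_L)\e^{-\i th_L}\delta_x$. By uniform approximation we may replace each $r_j\circ\varrho_i$ by a polynomial $g_i$. The matrix $\bigoplus_ig_i(h_{I_i})-\sum_i1_{I_i}g_i(h_L)$ has a bounded number of nonzero entries, and they are bounded.

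In \eqref{poisson}, the terms $\pm m$ combine into integrals of smooth periodic functions of $k$. For $|m|>T+2$ these are $O(|mL|^{-N})$ for every $N$. For fixed $s>0$ the other terms are $O(L^{-1/3})$, uniformly in $x,z$, by van der Corput's lemma. We may thus replace the kernel by the finite sum
\[
\sum_i\sum_{|m|\le T+2}1_{I_i}\,g_i\,\frac{\e^{\i kx}-\e^{-\i kx}}{\i\sqrt{2\pi v}}\,\e^{2\i mLk-\i tE},
\]
where $1_{I_i}$ is a projection in $\ell^2(\nn)$.

Let $\mathsf x$ be the position operator and let $f\in L^2$ be fixed. On sine series, $\cos(\theta\mathsf x/L)$ is the mean of the translations of $k$ by $\pm\theta/L$. So on the vectors $f\e^{\i\ell k-\i tE}$ with $\ell/L\to c$, it acts asymptotically as multiplication by $\cos(\theta(c-sv))$. By L\'evy's continuity theorem, $1_{I_i}$ acts asymptotically as multiplication by $1_{]\xi_{i-1},\xi_i]}(|c-sv|)$. Comparison with Lemma~\ref{delay} gives the result, first for each $s>0$ and then by dominated convergence.
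\end{proof}

Set $\psi_x(t)=\tau_L^t(a_x)$ for $t\ge0$ and $\psi_x(t)=0$ for $t<0$, and let $F_y(t)=F_y(\psi(t))$. With $U^L(t)=\e^{-\i th_L}$, Duhamel's formula reads
\begin{equation}\label{duhamel}
\psi_x(t)=\psi_x^0(t)-\i\lambda\int_0^tU^L_{xy}(t-u)F_y(u)\,\d u .
\end{equation}
For fixed $x$ we \emph{define} the incoming field $\chi_x$ by \eqref{YF}, so that for $t\ge0$
\begin{equation}\label{chi}
\chi_x(t)=\psi_x^0(t)-\i\lambda\int_0^t(U^L-U)_{xy}(t-u)F_y(u)\,\d u .
\end{equation}
By \eqref{YF}, $\chi_x$ is bounded and uniformly continuous on $[0,\infty[$, uniformly in $L$. Moreover $\|\chi_x\|\le2$ for $x\le R$, so \eqref{J} holds.

By \eqref{poisson}, $-\i\lambda U^L_{xy}=-2\lambda\sum_m(d_{2mL+x,y}-d_{2mL-x,y})$, where
\[
d_{\ell,y}(t)=\frac1{2\pi}\int_0^\pi\sin(ky)\,\e^{\i\ell k+\i t\cos k}\,\d k
\]
is the convolution kernel of the multiplier $D_\ell\,p_y$. For fixed $x$, the term $m=0$ is $-\i\lambda U_{xy}$. Two integrations by parts give, for $\ell\neq0$,
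\begin{equation}\label{nonstat}
|d_{\ell,y}(t)|\le C\ell^{-2}\qquad\text{if }\ell t\le0\text{ or }|t|\le\tfrac23|\ell| .
\end{equation}
For $j=0,1,2,\dots$ put
\[
G^{[j]}=-2\lambda D_0\,p_y\big(1_{[0,jL]}F_y\big).
\]

\begin{proposition}[Molecular chaos]\label{chaos}
For fixed $x$ and every $j$, the fields $1_{[0,jL]}\chi_x^\#$ are limits of retarded connected polynomials.
\end{proposition}

\begin{proof}
The case $j=0$ is trivial. Assume the claim for $j$. It then also holds for the time shifts of these fields. By Lemma~\ref{bounded}(2), a product of an odd number of such shifts is a limit of retarded polynomials of odd degrees. On $[0,jL]$, the series \eqref{J} involves only $1_{[0,jL]}\chi$. It converges in norm, and by uniform continuity its integrals are limits of Riemann sums. Hence $1_{[0,jL]}F_y^\#$ is a limit of retarded polynomials of odd degrees.

Let $0\le t\le(j+1)L$ in \eqref{chi}. By \eqref{nonstat}, three contributions are $O(1/L)$ in norm: that of the times $u>jL$, that of the terms $m<0$, and that of the terms $m>j+1$. In the remaining terms, \eqref{nonstat} allows us to extend the integral to all of $[0,jL]$ with the same error. Therefore
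\begin{equation}\label{echo}
\chi_x=\psi_x^0+\sum_{m=1}^{j+1}(D_{2mL+x}-D_{2mL-x})G^{[j]}+O(1/L)
\end{equation}
on $[0,(j+1)L]$. Lemmas~\ref{delay} and~\ref{free} now give the claim for $\chi_x$. The same argument applies to $\chi_x^*$, because $k(-E)=\pi-k(E)$ implies $(D_\ell X)^*=(-1)^\ell D_\ell X^*$.
\end{proof}

Put $G=G^{[T]}$. For $x$ in the bulk, the argument leading to \eqref{echo}, applied to \eqref{duhamel}, gives on $0<s<T$
\begin{equation}\label{bulk}
\psi_x=\psi_x^0+\sum_{m\ge0}D_{2mL+x}G-\sum_{m\ge1}D_{2mL-x}G\qquad\text{in }\cK.
\end{equation}
Only finitely many terms contribute, and all delays are positive. So $1_{[0,TL]}\psi_x^\#$ is also a limit of connected polynomials. By Lemma~\ref{bounded}(1), the fields $\chi^\#_x$, the bulk fields $\psi_x^\#$, and their time shifts asymptotically obey Wick's rule. It remains to compute their two-point functions.

By gauge invariance, $\omega(\chi\chi)=\omega(\psi\psi)=0$. The fields $\psi_x$ satisfy the CAR at equal times. For $\chi$ we claim that, for $s>0$ and fixed $u$,
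\begin{equation}\label{car}
\{\chi_x(sL+u),\chi^*_{x'}(sL)\}\to U_{xx'}(u)\qquad\text{in norm.}
\end{equation}
To see this, start Duhamel's formula at time $t_0=sL-r$. The contribution of the times before $t_0$ to the integral in \eqref{YF} is $O(r^{-1/2})$. Hence $\chi_x(sL+u)$ differs from $\tau_L^{t_0}(\psi_x^0(r+u))$ by $O(r^{-1/2})+o(1)$. The claim follows on letting $L\to\infty$ and then $r\to\infty$.

Define the locally finite sum
\[
\Xi=\sum_{m\in\zz}D_{2mL}G^0+\sum_{m\ge1}D_{2mL}G,\qquad\text{and put}\qquad n(s,E)=2\pi v\,W_{\Xi,\Xi}(s,E).
\]
For fixed $x$, let $\chi^+_x(t)=\chi_x(t)-\i\lambda\int_0^{TL}U_{xy}(t-u)F_y(u)\,\d u$ be the outgoing field. Lemma~\ref{free}, \eqref{echo} and \eqref{bulk} say that, on $0<s<T$,
\begin{equation}\label{three}
\chi_x=2\i\sin(kx)\,\Xi,\qquad\chi^+_x=2\i\sin(kx)\,(\Xi+G),\qquad\psi_x=(D_{x-2L}-D_{-x})\,\Xi,
\end{equation}
with $x$ fixed in the first two identities and in the bulk in the third.

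The first identity gives $W_{\chi_x,\chi_{x'}}=\phi_x\phi_{x'}\,n$. Together with \eqref{W}, \eqref{car} and Wick's rule, this shows that $0\le n\le1$ for $0<s<T$. It also shows that every joint moment of the operators $\chi_x^\#(sL+u)$ converges in $L^1([0,T])$ to the corresponding moment of the $\tau_0^u(a_x^\#)$ in the state $\omega_{n_s}$. By \eqref{YF} and \eqref{J}, the fields $\psi_x$ (for fixed $x$) and $\chi_x^+$ are given in terms of $\chi$ by the norm convergent series \eqref{series}. There are two consequences.

First, $\omega_{L,s}(B)\to\omega_{n_s}(\gamma_-^{-1}(B))$ for every local $B\in\cO_\nn$. Second, $W_{\chi_1^+,\chi_1^+}=\phi_1^2\,\cC n_s$, which by \eqref{three} means
\[
2\pi v\,W_{\Xi+G,\Xi+G}(s,E)=(\cC n_s)(E).
\]
Since $\Xi=D_{2L}(\Xi+G)$, Lemma~\ref{delay} gives $n(s+2/v,E)=(\cC n_s)(E)$ for $0<s<T$. On $0<s<2/v$ we have $\Xi=G^0+D_{2L}G^0$. These two terms have disjoint supports, and $\epsilon r_1(p)^2+(1-\epsilon)r_2(p)^2=p$. This gives the initial condition in \eqref{kin}. Thus $n$ coincides with the solution of the kinetic equation for $0<s<T+2/v$.

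Finally, consider the third identity in \eqref{three}. All coefficients occurring in $\Xi$ are even integers. The top coefficients of $D_{x-2L}\Xi$ and of $D_{-x}\Xi$ therefore lie in $\xi+2\zz$ and in $-\xi+2\zz$. The four classes $\pm\xi,\pm\xi'$ modulo $2$ are distinct, so by \eqref{orth} the corresponding four fields are mutually orthogonal. In particular, fields near $\xi L$ and fields near $\xi'L$ are asymptotically uncorrelated. For $x=\lfloor\xi L\rfloor$, Lemma~\ref{delay} gives
\[
\omega(\psi^*_{x+z}\psi_{x+z'})\to\int_{-1}^1\Big[\e^{\i k(z'-z)}n\Big(s+\frac{2-\xi}v,E\Big)+\e^{-\i k(z'-z)}n\Big(s+\frac\xi v,E\Big)\Big]\frac{\d E}{2\pi v},
\]
which equals $\omega_{w_{s,\xi}}(a_z^*a_{z'})$. This proves Theorem~\ref{kinetic}.\hfill$\Box$

\medskip
We record a law of large numbers which holds at every macroscopic time.

\begin{lemma}\label{lln}
Let $I=\Lambda_L\cap\,]\xi'L,\xi''L]$, let $g$ be real and continuous, and let $K=L^{-1}\d\Gamma(g(h_I))$. For every $s\ge0$, the spectral measure of $K$ in the state $\omega_{L,s}$ converges weakly to the Dirac measure at
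\[
\mathsf k(s)=\int_{\xi'}^{\xi''}\!\int_{-\pi}^\pi g(E)\,w_{s,\xi}(k)\,\frac{\d k}{2\pi}\,\d\xi.
\]
\end{lemma}

\begin{proof}
We may assume that $g$ is a polynomial. Up to $O(1/L)$, $LK$ is then, after division by $L$, an average of translates of one local observable over $I$. Theorem~\ref{kinetic} and dominated convergence in the two positions give $\omega_{L,s}((K-\mathsf k(s))^2)\to0$ in $L^1_{\rm loc}(\d s)$. These functions of $s$ are equicontinuous, because $\|[H_L,K]\|=O(1/L)$ and $\mathsf k$ is continuous. Hence they converge for every $s$.
\end{proof}

Take $I=\Lambda_L$ and $g(E)=1$ or $g(E)=E$. Since $\d\Gamma(1)$ and $H_L$ are conserved and $V$ is bounded, we obtain:
\begin{equation}\label{conserved}
\int_0^1\!\int_{-\pi}^\pi E^jw_{s,\xi}(k)\,\d k\,\d\xi\quad\text{is independent of $s$ for }j=0,1.
\end{equation}

\subsection{Proof of Theorem~\ref{H}}

We first show that a small entropy production forces the outgoing state to be almost quasi-free.

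\begin{lemma}\label{entropy}
For all $n\in\cN$, $\sigma[n]\ge0$. If $A=a^\#(f_1)\cdots a^\#(f_{2p})$ with $\|f_i\|_\infty\le1$, then
\[
|\omega_n(\gamma(A))-\omega_{\cC n}(A)|\le C_p\,\sigma[n]^{1/2},
\]
where $C_p$ depends only on $p$.
\end{lemma}

\begin{proof}
In the orthonormal basis $\e^{\i\pi jE}/\sqrt2$, $j\in\zz$, the automorphism $\alpha=\tau_0^\pi$ is the shift. Let $\rho$ and $\rho'$ be the restrictions of $\omega_n\circ\gamma$ and $\omega_{\cC n}$ to $N$ consecutive modes. They have the same two-point function and $\rho'$ is quasi-free. Hence the relative entropy is $S(\rho|\rho')=S(\rho')-S(\rho)$. Since $\gamma$ commutes with $\alpha$, the facts in \ref{A-ent} give
\[
\liminf_{N\to\infty}\frac{S(\rho)}N\ge h_{\omega_n\circ\gamma}(\alpha)=h_{\omega_n}(\alpha)=\frac12\int\eta(n)\,\d E,\qquad
\lim_{N\to\infty}\frac{S(\rho')}N=\frac12\int\eta(\cC n)\,\d E.
\]
Therefore
\begin{equation}\label{deficit}
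0\le\limsup_{N\to\infty}\frac1NS(\rho|\rho')\le\frac12\sigma[n].
\end{equation}

Make a Jordan--Wigner transformation in an eigenbasis of the density of $\rho'$, with strings pointing to the right. Then $\rho'=\pi_1\otimes\dots\otimes\pi_N$, where the diagonal qubit states $\pi_l$ are also the marginals of $\rho$. Write
\[
\rho-\rho'=\sum_{l=1}^N\Delta_l,\qquad\Delta_l=(\rho_{\le l}-\rho_{<l}\otimes\pi_l)\otimes\pi_{l+1}\otimes\dots\otimes\pi_N .
\]
The relative entropies $S(\rho_{\le l}|\rho_{<l}\otimes\pi_l)$ add up to $S(\rho|\rho')$. By Pinsker's inequality,
\[
\sum_l\|\Delta_l\|_1\le\sqrt{2NS(\rho|\rho')}.
\]
Let $m_l,m_l'$ be the two Majorana operators of the mode $l$. The operator $\Delta_l$ commutes with their strings, and its partial trace over the qubit $l$ vanishes. So its average over conjugation by $1,m_l,m_l',m_lm_l'$ is zero. It follows that, for every observable $Y$ of the $N$ modes,
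\begin{equation}\label{marton}
|\rho(Y)-\rho'(Y)|\le C\sqrt{NS(\rho|\rho')}\,\sup_{\|u\|=1}\|[a^\#(u),Y]\| .
\end{equation}

By Fej\'er's theorem we may assume that the $f_i$ are trigonometric polynomials in $\pi E$. Take $Y=\sum_j\alpha^j(A)$, the sum running over the $N-O(1)$ translates supported in our $N$ modes. By Bessel's inequality, $[a^\#(u),Y]$ is a sum of at most $2p$ operators
\[
Z=\sum_jz_j\,\alpha^j(M),\qquad\|z\|_2\le\sqrt2,
\]
where $M$ is an odd submonomial of $A$. Reordering with the CAR, we write $\{\alpha^i(M^*),\alpha^j(M)\}$ as a sum of boundedly many terms
\[
\pm\mathsf K_{ij}\,\alpha^i(M')\,\alpha^j(M'').
\]
Here $M',M''$ are submonomials of $M^*,M$, and $\mathsf K$ is an entrywise product of one or more Toeplitz matrices of norm at most $2$. By Schur's theorem, $\|\mathsf K\|\le2^{2p}$. Viewing the sum over $i,j$ as the product of a row, a matrix and a column, we get
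\[
\|Z\|^2\le\|\{Z^*,Z\}\|\le C_p.
\]
Insert this in \eqref{marton}, divide by $N$, and use \eqref{deficit} and the $\alpha$-invariance of both states.
\end{proof}

For $n\in\cN$ define the detailed balance defect on $\Delta$, and its integral at fixed $E_1$, by
\[
\Theta[n]=n_1n_2\tn_3\tn_4-\tn_1\tn_2n_3n_4,\qquad\cQ[n](E_1)=\int\Theta[n]\,\d E_3\,\d E_4 .
\]
Let $\cE=\{n\in\cN\;:\Theta[n]=0\text{ a.e.}\}$.

\begin{lemma}\label{boltzmann}
\ben
\item If $\|\cQ[n^{(j)}]\|_1\to0$, then a subsequence of $n^{(j)}$ converges in $L^1$ to an element of $\cE$. In particular, $\cE$ is compact in $L^1$.
\item If $n\in\cE$ and $\int\eta(n)\,\d E>0$, then $n=(1+\e^{\beta E-\nu})^{-1}$ for some real $\beta,\nu$.
\een
\end{lemma}

\begin{proof}
(1) Let $l=\log(n/\tn)$, and let $l^M$ be its truncation to $[-M,M]$, $M\ge1$. By symmetry,
\[
4\int\cQ\,l^M\,\d E=\int_\Delta\Theta\,(l_1^M+l_2^M-l_3^M-l^M_4).
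\]
Where all $|l_i|\le M$, the integrand is at least $\Theta^2$, because $(a-b)\log(a/b)\ge(a-b)^2$ on $]0,1]^2$. Where $|l_1|>M$, one of the two terms of $\Theta$ is at most $\e^{-M}$, and their integrals at fixed $E_1$ differ by $\cQ(E_1)$. So the integral of $|\Theta|$ over this set is at most $C\e^{-M}+\|\cQ\|_1$. The other three energies are treated in the same way. Hence
\[
\int_\Delta\Theta^2\le CM\big(\e^{-M}+\|\cQ\|_1\big)
\]
for every $M\ge1$, and $\|\Theta[n^{(j)}]\|_1\to0$.

Now put $E_1=E$, $E_3=E+u$, $E_4=E'$, $E_2=E'+u$, with $0<u<1$ and $E,E'\in\,]-1,1-u[$. Then
\begin{equation}\label{parallel}
\Theta=P(E)Q(E')-Q(E)P(E'),\qquad P=n\,\tn(\cdot+u),\quad Q=\tn\,n(\cdot+u).
\end{equation}
Let $\mathsf d=P-Q=n-n(\cdot+u)$ and $\mathsf m=P+Q\ge|\mathsf d|$. Then $2\Theta=\mathsf d(E)\mathsf m(E')-\mathsf m(E)\mathsf d(E')$ and $|\int\mathsf d\,|\le u$. Integrating first over $E'$ and then over $E$ gives
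\[
\|\mathsf d\|_1^2\le\|\mathsf d\|_1\|\mathsf m\|_1\le2\iint|\Theta|\,\d E\,\d E'+2u .
\]
Therefore $\limsup_j\frac1r\int_0^r\|n^{(j)}-n^{(j)}(\cdot+u)\|_1^2\,\d u\le r$ for $0<r<1$. So $n^{(j)}$ is asymptotically close to its averages over intervals of length $r$, and every weakly convergent subsequence converges in $L^1$. The limit satisfies $\Theta=0$.

(2) The set $\mathcal Z=\{0<n<1\}$ has positive measure, and so does $\mathcal Z\cap(\mathcal Z-u)$ for all small $u$. On the latter set $P$ and $Q$ are both positive. By \eqref{parallel}, for a.e.\ small $u$ and a.e.\ $E$, the numbers $P(E)$ and $Q(E)$ are both positive or both zero. If exactly one of $E$, $E+u$ lies in $\mathcal Z$, then exactly one of them vanishes. So $1_{\mathcal Z}(E+u)=1_{\mathcal Z}(E)$ a.e., and $\mathcal Z$ has full measure.

Now \eqref{parallel} says that $l(E+u)-l(E)=c(u)$ a.e. Translations are continuous in measure, so this holds for every small $u$, with $c$ continuous and additive. Hence $c(u)=-\beta u$, and $l(E)+\beta E$ is constant.
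\end{proof}

\begin{proposition}\label{rigid}
If $\sigma[n^{(j)}]\to0$, then $\|\cC n^{(j)}-n^{(j)}\|_1\to0$ and ${\rm dist}_{L^1}(n^{(j)},\cE)\to0$.
\end{proposition}

\begin{proof}
For $n\in\cN$ put $n'=\cC n$. By Wick's rule,
\[
\omega_{n'}\big(a(n'f)B\big)=\omega_{n'}\big(B\,a((1-n')f)\big)\qquad\text{for all }B\in\cO_\nn.
\]
Given $B$, approximate $\gamma^{-1}(B)$ in norm by polynomials in operators $a^\#(g)$ with bounded $g$. Lemma~\ref{entropy} then shows that
\begin{equation}\label{stein}
\sup_{\|f\|_\infty\le1}\Big|\omega_n\big(\gamma(a(n'f))B\big)-\omega_n\big(B\,\gamma(a((1-n')f))\big)\Big|\to0\qquad\text{as }\sigma[n]\to0 .
\end{equation}
The convergence is uniform for $B$ in a compact set.

Take $B=a^*(g)$ with $g=1$. By Lemma~\ref{vertex}, the left-hand side of \eqref{stein} equals $\|t_n(n'-n)\|_1$. Since $|t_n|\ge1/2$, the first assertion follows.

For the second we may assume that $n^{(j)}\to n$ weakly. Take for $B$ the Wick monomial of Lemma~\ref{vertex}. It stays in a compact set as the state varies. By the first assertion we may replace $n'$ by $n^{(j)}$ in the resulting integral. Using Lemma~\ref{vertex}(3) and $\lambda\neq0$, we obtain
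\begin{equation}\label{weight}
\int\Big|\int\mathsf w\;\Theta[n^{(j)}]\,\d E_3\,\d E_4\Big|\,\d E_1\to0
\end{equation}
for every weight $\mathsf w=\Gamma_n\,g_2g_3'g_4''$ with bounded $g,g',g''$. The weights for which \eqref{weight} holds form a closed subspace of $L^1(\Delta)$. Since $\Gamma_n\ne0$ a.e., this subspace is all of $L^1(\Delta)$. The choice $\mathsf w=1$ gives $\|\cQ[n^{(j)}]\|_1\to0$, and Lemma~\ref{boltzmann}(1) applies.
\end{proof}

The last ingredient expresses that particles with different speeds lose their relative phases.

\begin{lemma}\label{dephasing}
Let $I$ be a compact interval in $]-1,1[\,\setminus\{0\}$. Suppose that $|u(s,E)|\le1$, and that $u(\cdot,E)$ is periodic with period $2/v$ and has mean zero. Then, for all large $M$,
\[
\int_0^M\Big|\int_Iu(s,E)\,\d E\Big|^2\d s\le C_I,
\]
with $C_I$ independent of $u$ and $M$.
\end{lemma}

\begin{proof}
Choose a Schwartz function $\zeta$ with $|\zeta|\ge1$ on $[0,1]$ and $\hat\zeta$ supported in $[-1,1]$. Let $\hat g(\theta,E)$ be the Fourier transform in $s$ of $g=\zeta(s/M)u(s,E)$. It vanishes unless $|\theta-\pi pv(E)|\le1/M$ for some integer $p\ne0$. On $I$, both $v$ and $|v'|$ are bounded away from zero. So for given $\theta$ the relevant $|p|$ are comparable to $|\theta|$, and each of them contributes a set of energies of measure at most $C/(M|p|)$. The total measure is at most $C/M$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
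\[
\int\Big|\int_Ig\,\d E\Big|^2\d s\le\frac CM\iint|g|^2\,\d s\,\d E\le C_I .\qedhere
\]
\end{proof}

We can now prove Theorem~\ref{H}. A change of variables gives
\begin{equation}\label{change}
\int_0^1\!\int_{-\pi}^\pi f(w_{s,\xi}(k),E)\,\d k\,\d\xi=\int_{-1}^1\int_s^{s+2/v}f(n(u,E),E)\,\d u\,\d E .
\end{equation}
With $f=\eta$, the kinetic equation yields \eqref{balance}. Since $\sigma\ge0$ and $\mathsf S\le\log2$, we have $\int_0^\infty\sigma[n_s]\,\d s<\infty$. By Proposition~\ref{rigid}, for every $M$,
\begin{equation}\label{late}
\lim_{T\to\infty}\int_T^{T+M}\big(\|\cC n_s-n_s\|_1+{\rm dist}_{L^1}(n_s,\cE)\big)\,\d s=0 .
\end{equation}
All our functions are bounded, so convergence in $L^1$ and in $L^2$ are equivalent.

Let $u_T(\cdot,E)$ be the $2/v$-periodic function which equals $n(T+\cdot,E)$ on $[0,2/v[$. Let $\bar u_T(E)$ and ${\rm Var}_T(E)$ be its mean and variance over a period. By \eqref{kin} and \eqref{late},
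\[
u_T-n(T+\cdot,\cdot)\to0\quad\text{in }L^1([0,M]\times\,]-1,1[),\qquad\int_0^M{\rm dist}_{L^1}(u_T(s),\cE)\,\d s\to0.
\]

Fix $\delta>0$. Since $\cE$ is compact, there are finitely many disjoint intervals as in Lemma~\ref{dephasing} with the following property. The projection $\Pi$ which averages over each of them, and vanishes elsewhere, satisfies $\|n-\Pi n\|_2\le\delta$ for all $n\in\cE$. Applying Lemma~\ref{dephasing} to $u_T-\bar u_T$, we get
\[
\limsup_{T\to\infty}\frac1M\int_0^M\|u_T(s)-\Pi\bar u_T\|_2^2\,\d s\le2\delta^2+\frac{C_\Pi}M .
\]
If $2/v\le M$, the time average of $|u_T(s,E)-(\Pi\bar u_T)(E)|^2$ over $[0,M]$ is at least $\frac12{\rm Var}_T(E)$. Letting $M\to\infty$ and then $\delta\to0$ gives $\int{\rm Var}_T\,\d E\to0$.

The function $1/v$ is integrable, so \eqref{change} shows that $w_T-\bar u_T\to0$ in $L^1(\d k\,\d\xi)$. Also ${\rm dist}_{L^1}(\bar u_T,\cE)\to0$. Thus every sequence $T\to\infty$ has a subsequence along which $w_T$ converges in $L^1$ to some $n\in\cE$. The entropy of $n$ is at least $\mathsf S(0)>0$. By Lemma~\ref{boltzmann}(2), $n$ is a Fermi--Dirac distribution, and by \eqref{conserved} it satisfies \eqref{laws}. Hence $n=n_\eq$, and Theorem~\ref{H} follows.\hfill$\Box$

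\subsection{Proof of Theorem~\ref{main}}

By Theorem~\ref{H} and \eqref{change},
\[
\lim_{T\to\infty}\int_{-1}^1\int_T^{T+2/v}|n(s,E)-n_\eq(E)|\,\d s\,\d E=0 .
\]
For $0\le c\le2$, the interval $[T+c/v,T+1+c/v]$ is covered by $[T,T+2/v]$ and $[T+1,T+1+2/v]$. Therefore, for every $\xi$,
\[
\int_T^{T+1}\|w_{s,\xi}-n_\eq\|_{L^1(\d k)}\,\d s\to0,\qquad\int_T^{T+1}\|n_s-n_\eq\|_{L^1(\d E)}\,\d s\to0 .
\]
A quasi-free state depends weak-$*$ continuously on its distribution function. Parts (1) and (2) thus follow from Theorem~\ref{kinetic}.

For Part (3), note that $K$ commutes with the density matrix of $\omega_L$. The outcomes of the two measurements are therefore distributed according to the spectral measures of $K$ in the states $\omega_{L,0}$ and $\omega_{L,s}$. By Lemma~\ref{lln}, $\mathbb P_{K,L,s}$ converges to the Dirac measure at $\mathsf k(s)-\mathsf k(0)$. Theorem~\ref{H} gives the limit of this number as $s\to\infty$.\hfill$\Box$

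\appendix
\section{Summary of standard results}\label{app}

\subsection{Wick calculus}\label{A-wick}
See \cite{BR} for quasi-free states. The GNS space of $\omega$ is a Fock space, on which Wick ordering is normal ordering. A Wick monomial with an $L^2$ kernel preserves the finite particle vectors. On vectors with a given number of particles it is bounded by a constant times the norm of its kernel.

A product of Wick monomials is the sum over all contractions between different factors. The $L^2$ norm of a contraction of two kernels is at most a constant times the product of their norms.

The densities $\epsilon$ and $1-\epsilon$ are constants in $]0,1[$. Hence the norm of $P\Omega$ is equivalent, in each degree, to that of the antisymmetrized kernel of $P$. For the same reason, a monomial $P$ as in \eqref{mono} is an eigenvector of the modular group of $\omega$, and the KMS condition reads
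\begin{equation}\label{kms}
\omega(P^*XP)=c_P\,\omega(PP^*X).
\end{equation}
The constant $c_P>0$ depends only on $\epsilon$ and on the types of $b_1,\dots,b_d$. By continuity in the kernels, \eqref{kms} holds for $X=(Y-Q)^*(Y-Q)$, with $Y$ in the CAR algebra and $Q$ a Wick polynomial.

\subsection{Dynamical entropy}\label{A-ent}
Let $\alpha$ be the shift on the CAR algebra over $\ell^2(\zz)\simeq L^2(]-1,1[)$. For an $\alpha$-invariant state $\varphi$, let $h_\varphi(\alpha)$ be the entropy of Connes, Narnhofer and Thirring, and let $\varphi_N$ be the restriction of $\varphi$ to $N$ consecutive modes.
\ben
\item If an automorphism $\gamma$ commutes with $\alpha$, then $h_{\varphi\circ\gamma}(\alpha)=h_\varphi(\alpha)$ \cite{CNT}.
\item $h_\varphi(\alpha)\le\liminf_NS(\varphi_N)/N$. This follows from the Kolmogorov--Sinai theorem of \cite{CNT} and the monotonicity of the entropy functional; see also \cite{NS}.
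\item For every $n\in\cN$, $h_{\omega_n}(\alpha)=\frac12\int_{-1}^1\eta(n)\,\d E$. This is the formula of St\o rmer and Voiculescu \cite{SV} for a unitary with simple Lebesgue spectrum; see also \cite[Chapter~13]{NS}.
\item For $\varphi=\omega_n$, $\lim_NS(\varphi_N)/N=\frac12\int_{-1}^1\eta(n)\,\d E$, by Szeg\H o's theorem.
\een

\subsection{Two classical theorems}
A nonzero bounded holomorphic function in a half-plane has nonzero boundary values almost everywhere (F.~and M.~Riesz). The norm of the entrywise product of two matrices is at most the product of their norms (Schur).

\end{document}
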